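\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\def\triv{\mathbf{1}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\bS{\mathbf{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The parity conjecture and the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
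The parity conjecture only asks for the rank of a group of algebraic cycles modulo 2. We show that, for motives with coefficients over a finite field, it is equivalent to the full Tate conjecture. It therefore implies the Birch--Swinnerton-Dyer conjecture and the finiteness of Tate--Shafarevich groups over global function fields. More generally, the Tate conjecture over any finitely generated field and the Hodge conjecture are each equivalent to their own reduction modulo 2, or modulo any integer $m\ge 2$. The proofs rest on an extension to reductive groups of Jordan's theorem on permutation characters.
\end{abstract}

\maketitle

\section{Introduction}

For an abelian variety $A$ over a global field $K$, the parity conjecture is the formula $(-1)^{\rk A/K}=w(A/K)$, where $w(A/K)$ is the global root number. The usual approach is to prove it for Selmer ranks, and then to assume that the Tate--Shafarevich group is finite. See \cite{DD} for elliptic curves over number fields, \cite{TY} for abelian varieties over function fields, and \cite{Dok} for the behaviour under base change. As Dokchitser points out in \cite{Dok}, very few results avoid a finiteness hypothesis. One may ask whether this reflects the methods, or whether a statement about ranks modulo 2 is really as hard as one about the ranks themselves.

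We answer this question in positive characteristic, for the parity conjecture for algebraic cycles of arbitrary codimension. Let $k$ be a finite field, $\ell$ a prime different from its characteristic, and $\Lambda=\bar\Q_\ell$. A {\em variety} is a smooth projective $k$-scheme of pure dimension, and $H^i(X)=H^i(X_{\bar k},\Lambda)$. A {\em motive} is a triple $M=(X,e,j)$, where $j\in\Z$ and $e$ is a $\Lambda$-linear combination of algebraic self-correspondences of $X$ of degree 0 that acts on cohomology as an idempotent. Artin twists are the case where $e$ comes from a finite group acting on $X$. Write $N^j(X)$ for the $\Lambda$-vector space of cycles of codimension $j$ modulo numerical equivalence, and set
$$
 \rk M=\dim eN^j(X),\qquad P_M(T)=\det\bigl(1-T\Frob\mid eH^{2j}(X)(j)\bigr).
$$
The Tate conjecture, in its full form \cite{TateMot}, is the equality $\rk M=\ord_{T=1}P_M(T)$. We say that $M$ has a {\em self-dual $L$-function} if
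$$
 P_M(T)=w(M)\,T^{\deg P_M}P_M(1/T)
$$
for a sign $w(M)=\pm1$, its {\em root number}. This is automatic when $e$ has rational coefficients. The parity conjecture for such a motive is
$$
 (-1)^{\rk M}=w(M).
$$
When $X$ is a surface fibred over a curve and $M=(X,1,1)$, this is the parity conjecture for the Jacobian of the generic fibre.

\begin{theorem}[see Theorem \ref{thm:finite}, Corollary \ref{cor:bsd}]
\label{thm:intromain}
For a finite field $k$, the following are equivalent.
\begin{enumerate}[leftmargin=*]
\item Every motive over $k$ with a self-dual $L$-function and root number $-1$ has positive rank.
\item The parity conjecture holds for all motives over $k$ with a self-dual $L$-function.
\item The full Tate conjecture holds for all varieties over $k$, in all codimensions.
\end{enumerate}
If they hold, then every abelian variety over a global function field containing $k$ has finite Tate--Shafarevich group and satisfies the Birch--Swinnerton-Dyer conjecture.
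\end{theorem}

Thus a construction of one cycle whenever the sign is $-1$ would account for all the cycles that are expected to exist, whatever the order of vanishing. More restricted forms of the parity conjecture also have strong consequences.

\begin{theorem}[see Theorem \ref{thm:rational}, Corollary \ref{cor:varieties}]
\label{thm:introweak}
Let $k$ be a finite field.
\begin{enumerate}[leftmargin=*]
\item If the parity conjecture holds for motives over $k$ with rational coefficients, then Frobenius acts semisimply on the cohomology of every variety over $k$. Moreover, the $\ell^\infty$-Selmer rank of every abelian variety over a global function field containing $k$ equals its analytic rank.
\item If it holds just for the motives $(X,1,j)$, then every variety over $k$ satisfies the standard conjecture of Lefschetz type.
\end{enumerate}
\end{theorem}

The phenomenon is not special to finite fields. If $k$ is any finitely generated field, let $t(M)$ be the multiplicity of the trivial representation among the composition factors of the Galois module $eH^{2j}(X)(j)$. If $k=\C$, use singular cohomology with $\Lambda=\C$, and let $t(M)$ be the dimension of the image under $e$ of the span of the Hodge classes in $H^{2j}(X)(j)$. The equality $\rk M=t(M)$ for all $M$ is the full Tate conjecture in the first case, and is equivalent to the Hodge conjecture in the second.

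\begin{theorem}[see Theorem \ref{thm:modm}]
\label{thm:intromodm}
Let $k$ be a finitely generated field or $\C$, and let $m\ge 2$. If $\rk M\equiv t(M)\bmod m$ for all motives over $k$, then $\rk M=t(M)$ for all motives over $k$. In particular, the Hodge conjecture is equivalent to the Hodge conjecture modulo $2$.
\end{theorem}

In \cite{Dok}, an induction theorem for permutation characters is used to carry the parity conjecture from small extensions to large ones. Here the finite Galois group is replaced by a motivic Galois group $G$, whose invariants are the algebraic cycles. The Tate or Hodge classes are counted by the invariants of a subgroup $H$, and the role of the permutation character is played by the ring of regular functions
$$
 \Ind_H^G\triv=\C[G/H]\simeq\bigoplus_V (V^*)^{\oplus\dim V^H},
$$
where $V$ runs over the irreducible representations of $G$. The group-theoretic input is that this is never congruent to $\triv$, unless $H=G$.

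\begin{theorem}\label{thm:ind}
Let $G$ be a reductive group over $\C$, let $H\ne G$ be a closed reductive subgroup, and let $m\ge 2$. Then $G$ has a non-trivial irreducible representation $V$ with
$$
 \dim V^H\not\equiv 0\mod m.
$$
If $H$ meets every connected component of $G$, one can take $\dim V^H\equiv 1\bmod m$.
\end{theorem}

Reductive groups are not assumed to be connected, and their representations are algebraic. For finite groups, Theorem \ref{thm:ind} follows from Jordan's theorem that a transitive permutation group of degree at least 2 has an element with no fixed points \cite{SerreJ}. There is one further difficulty: outside finite fields, the construction of $G$ requires the K\"unneth standard conjecture. In \S\ref{s:det} we deduce this from the congruences, using permutation characters of symmetric groups.

The closest earlier results are Geisser's criterion \cite{Gei} that the Tate conjecture over a finite field holds if simple motives are determined by their Frobenius (see also \cite{Kahn}), and Moonen's Tannakian proof \cite{Moo} that the Tate conjecture implies semisimplicity in characteristic 0. The idea of recovering a subgroup from the dimensions of its invariants is that of Larsen and Pink \cite{LP}; here only the residues of these dimensions are available. The classes used in \S\ref{s:det} are variants of the determinant of a cohomology group, a well-known example of a Hodge class that is not known to be algebraic (see \cite{Voi}). The group $G$ is due to Jannsen \cite{Jan} and Andr\'e--Kahn \cite{AK1,AK2}. Recently the Tate conjecture has been proved for abelian varieties over finite fields \cite{OAI}, and the finiteness of Tate--Shafarevich groups over number fields has been announced (see \cite{Geh}). We use neither result.

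We should stress what is not proved here. We establish no new case of the parity conjecture. Nor do we show that the parity conjecture for abelian varieties alone forces their Tate--Shafarevich groups to be finite: even for an elliptic curve, the argument uses cycles of higher codimension on powers of the associated surface.

\section{Proof of the induction theorem}

This section is devoted to Theorem \ref{thm:ind}.

\begin{notation}
We write $G^0$ for the identity component of $G$. A {\em graded domain} is a finitely generated integral $\C$-algebra $S=\bigoplus_{n\ge0}S_n$ with $S_0=\C$ and $S\neq\C$.
\end{notation}

We need two facts about rational singularities.

\begin{theorem}\label{thm:ratsing}
Let $S$ be a graded domain with irrelevant ideal $\mathfrak m$.
\begin{enumerate}[leftmargin=*]
\item {\rm (Boutot \cite{Bou})} If $S$ has rational singularities, then so does its ring of invariants under an algebraic action of a reductive group.
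\item {\rm (Flenner \cite{Fle}, Watanabe \cite{Wat})} If $S$ is normal, it has rational singularities if and only if it is Cohen--Macaulay, has rational singularities away from $\mathfrak m$, and the local cohomology module $H^{\dim S}_{\mathfrak m}(S)$ vanishes in all degrees $\ge 0$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:hilbert}
Let $R$ be a graded domain with rational singularities, and let a reductive group $H$ act on $R$ algebraically by graded automorphisms. If $R^{H^0}\ne\C$, then for every $m\ge2$ there is an $n\ge1$ with $\dim R_n^H\equiv1\bmod m$.
\end{lemma}

\begin{proof}
Take a non-zero $H^0$-invariant element that is homogeneous of positive degree. The product of its translates under $H/H^0$ is non-zero and $H$-invariant, so $R^H$ is a graded domain. For a suitable $r\ge1$, the ring $S=\bigoplus_n R^H_{rn}$ is generated by $S_1=R_r^H$. It is the ring of invariants of $H\times\mu_r$, so it has rational singularities by Theorem \ref{thm:ratsing}(1).

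Let $P\in\Q[x]$ be the Hilbert polynomial of $S$. The Grothendieck--Serre formula and Theorem \ref{thm:ratsing}(2) give
$$
 \dim S_n-P(n)=\sum_i(-1)^i\dim H^i_{\mathfrak m}(S)_n=0\qquad\text{for all }n\ge0.
$$
In particular $P(0)=1$. Hence $\dim S_n\equiv1\bmod m$ whenever $n$ is divisible by $m$ times the common denominator of the coefficients of $P$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $G$ be reductive and $\lambda$ a dominant weight of $G^0$. Let $U_n$ be the irreducible representation of $G^0$ of highest weight $n\lambda$, and let $G_1\le G$ be the stabiliser of the isomorphism class of $U_1$.
\begin{enumerate}[leftmargin=*]
\item $G_1$ is the stabiliser of the class of $U_n$ for every $n\ge1$.
\item For every $r\ge1$, the Cartan product makes $\bigoplus_nU_{rn}$ a graded domain with rational singularities.
\item For $r=[G_1:G^0]$, the action of $G^0$ on this ring extends to an action of $G_1$ by graded automorphisms.
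\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $G/G^0$ acts on highest weights through linear automorphisms of the weight lattice, which is torsion-free.

(2) By the Borel--Weil theorem, this is the section ring $\bigoplus_nH^0(Y,\mathcal L^n)$ of a very ample line bundle on a flag variety $Y$ of $G^0$. If $Y$ is a point, it is a polynomial ring in one variable. Otherwise it is normal and is smooth away from the vertex. By Bott's theorem, $H^i(Y,\mathcal L^n)=0$ for $0<i<\dim Y$ and all $n\in\Z$, and for $i=\dim Y$ and $n\ge0$. These groups are the graded pieces of $H^{i+1}_{\mathfrak m}$, so Theorem \ref{thm:ratsing}(2) applies.

(3) Let $\tilde G$ be the group of pairs $(g,a)\in G_1\times\GL(U_1)$ such that $axa^{-1}=gxg^{-1}$ on $U_1$ for all $x\in G^0$. By Schur's lemma it is a central extension of $G_1$ by $\C^\times$, and it contains $G^0$ as a normal subgroup. The quotient $\tilde G/G^0$ is a central extension of a group of order $r$ by $\C^\times$, so its class is killed by $r$. Thus $\tilde G$ has a character $\psi$ that is trivial on $G^0$ and is $z\mapsto z^r$ on $\C^\times$.

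The kernel of $\Sym^nU_1\to U_n$ is the sum of the other $G^0$-isotypic components, so it is stable under $\tilde G$. Hence $\tilde G$ acts on the ring $\bigoplus_nU_{rn}$. After twisting the action on $U_{rn}$ by $\psi^{-n}$, it acts through $G_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
\underline{Case 1: $HG^0\ne G$}.
Let $\pi$ be the permutation character of the finite group $G/G^0$ on $G/HG^0$. By Frobenius reciprocity,
$$
 \pi=\triv+\sum_{V\ne\triv}(\dim V^H)\,\chi_V,
$$
where $V$ runs over the irreducible representations of $G/G^0$. Since $\pi$ has mean 1 and $\pi(1)>1$, there is a $g$ with $\pi(g)=0$. If $m$ divided every $\dim V^H$ in the sum, then evaluating at $g$ would show that $-1/m$ is an algebraic integer.

\underline{Case 2: $HG^0=G$}.
As $H\neq G$, we have $H^0\ne G^0$. As $H^0$ is reductive, $G^0/H^0$ is affine, so it has non-constant regular functions. Therefore some non-trivial irreducible representation of $G^0$ has a non-zero $H^0$-invariant vector. Let $\lambda\ne0$ be its highest weight, and take $G_1$ and $R=\bigoplus_nU_{rn}$ as in Lemma \ref{lem:cone}(3). Then $R^{H^0}\ne\C$. Lemma \ref{lem:hilbert}, applied to $H_1=H\cap G_1$, gives an $n\ge1$ with $\dim R_n^{H_1}\equiv1\bmod m$.

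Set $V=\Ind_{G_1}^GR_n$. By Lemma \ref{lem:cone}(1), its restriction to $G^0$ is a sum of pairwise non-isomorphic non-trivial irreducible representations, which $G$ permutes transitively. So $V$ is irreducible and non-trivial. Since $G=HG_1$, Mackey's formula identifies its restriction to $H$ with $\Ind_{H_1}^HR_n$. Hence $\dim V^H=\dim R_n^{H_1}\equiv1\bmod m$.
\end{proof}

\section{Determinants and the standard conjectures}\label{s:det}

In this section we show that the congruences imply the standard conjectures of K\"unneth and Lefschetz type.

\begin{notation}
From now on, either $k$ is finitely generated and $\Lambda=\bar\Q_\ell$, or $k=\Lambda=\C$. We write $\Pi$ for the absolute Galois group of $k$ in the first case. In the second, $\Pi$ is the complex Mumford--Tate group of the Hodge structures under discussion together with $\Q(1)$. In both cases $t(X,e,j)$ is the multiplicity of $\triv$ among the composition factors of the $\Pi$-module $eH^{2j}(X)(j)$.

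A cohomology class is {\em algebraic} if it is a $\Lambda$-linear combination of cycle classes. Algebraic classes in $H^{2j}(X)(j)$ are $\Pi$-invariant and surject onto $N^j(X)$, so
$$
 \delta(M)=t(M)-\rk M\ge 0.
$$

The symmetric group $S_n$ acts on $X^n$. For $\Gamma\le S_n$, we write $e_\Gamma\in\Q[S_n]$ for the average over $\Gamma$. For a partition $\lambda$ of $n$, we write $V_\lambda$ for the corresponding irreducible representation and $e_\lambda\in\Q[S_n]$ for a primitive idempotent that belongs to it.
\end{notation}

Let $X$ have dimension $d$. The K\"unneth conjecture for $X$ says that the components $\Delta_i\in H^i(X)\otimes H^{2d-i}(X)$ of the diagonal $\Delta$ are algebraic. The Lefschetz conjecture is equivalent to the existence, for every $i\le d$, of an algebraic correspondence that induces an isomorphism $H^{2d-i}(X)\to H^i(X)$ (\cite{Kle} \S4). Being an isomorphism is a Zariski open condition, so it does not matter whether this correspondence has coefficients in $\Lambda$ or in $\Q$.

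\begin{lemma}\label{lem:perm}
Let $m\ge2$, and suppose that $m\mid\delta(Y,1,j)$ for all varieties $Y/k$ and all $j$. Then $m\mid\delta(X^n,e_\lambda,j)$ for all $X$, all $j$ and all partitions $\lambda$ of $n$.
\end{lemma}

\begin{proof}
Decomposing $e_\Gamma$ into orthogonal primitive idempotents gives
$$
 \delta(X^n,e_\Gamma,j)=\sum_\lambda\langle\Ind_\Gamma^{S_n}\triv,V_\lambda\rangle\,\delta(X^n,e_\lambda,j).
$$
Every character of $S_n$ is a $\Z$-linear combination of permutation characters. So it is enough to show that $m\mid\delta(X^n,e_\Gamma,j)$ for all $\Gamma\le S_n$ and $j\ge0$.

The Godeaux--Serre construction \cite{SerreT} gives a smooth complete intersection $Z/k$ of dimension $r>2j$ on which $\Gamma$ acts freely by projective linear maps. (Over a finite field, use the Bertini theorem of \cite{Poo} in the construction.) Let $h$ be its hyperplane class. By the weak Lefschetz theorem, every $z\in H^{2j}(X^n\times Z)(j)$ is uniquely a sum
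$$
 z=\sum_{a=0}^jx_a\otimes h^a,\qquad x_a\in H^{2j-2a}(X^n)(j-a).
$$
The push-forward of $z\cdot h^{r-a}$ to $X^n$ is $(\deg Z)\,x_a$. So $z$ is algebraic, or algebraic and numerically trivial, if and only if all the $x_a$ are. The decomposition respects the actions of $\Gamma$ and $\Pi$. Taking $\Gamma$-invariants, we find that the variety $Y=(X^n\times Z)/\Gamma$ has
$$
 \delta(Y,1,j)=\sum_{a=0}^j\delta(X^n,e_\Gamma,j-a).
$$
The same formula holds with $j-1$ in place of $j$. Hence $\delta(X^n,e_\Gamma,j)=\delta(Y,1,j)-\delta(Y,1,j-1)$ is divisible by $m$.
\end{proof}

\begin{lemma}\label{lem:line}
Let $X$ be a non-empty variety of dimension $d$. Write $H^i=H^i(X)$, $b_i=\dim H^i$ and $b=\sum_ib_i$, and set
$$
 a_i=2b(d+1-i)\quad(0\le i\le d),\qquad n=\sum_{i\le d}a_ib_i,\qquad 2s=\sum_{i\le d}i\,a_ib_i.
$$
There is a partition $\lambda$ of $n$ for which $e_\lambda H^{2s}(X^n)$ is one-dimensional, with $\prod_i\GL(H^i)$ acting on it by $\prod_{i\le d}(\det{}_{H^i})^{a_i}$.
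\end{lemma}

\begin{proof}
Regard $H^*=\bigoplus_i H^i$ as a super vector space. Then $e_\lambda H^*(X^n)$ is the Schur functor $\bS_\lambda(H^*)$. We use two standard properties (\cite{BR}, \cite{DelT} \S1). First,
$$
 \bS_\lambda(A\oplus B)=\bigoplus_{\mu\subseteq\lambda}\bS_\mu(A)\otimes\bS_{\lambda/\mu}(B).
$$
Second, if $A$ has even dimension $r$ and odd dimension $c$, then $\bS_\mu(A)=0$ unless every box of $\mu$ lies in the first $r$ rows or in the first $c$ columns.

Let $r_i$ and $c_i$ be the even and odd dimensions of $H^{\le i}$. Let $B_i$ be the union of the first $r_i$ rows and the first $c_i$ columns of the quadrant, and let $B_{-1}=\emptyset$. If $i$ is even, $B_i\setminus B_{i-1}$ is a horizontal strip with $b_i$ rows, and we let $R_i$ consist of its first $a_i$ columns. If $i$ is odd, it is a vertical strip with $b_i$ columns, and we let $R_i$ consist of its first $a_i$ rows. As $a_i\ge a_{i+1}+b$ and $a_d\ge b$, the union $\lambda=R_0\cup\dots\cup R_d$ is a Young diagram. It has $n$ boxes. Put $\lambda^i=\lambda\cap B_i$.

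Decompose $\bS_\lambda(H^*)$ according to the number $n_i$ of tensor factors taken from each $H^i$. The two properties, applied to $H^{\le i}\oplus H^{>i}$, show that a non-zero piece has
$$
 n_0+\dots+n_i\le|\lambda^i|\qquad\text{for all }i.
$$
Its cohomological degree is $\sum_i(n-n_0-\dots-n_i)$. This is at least $\sum_i(n-|\lambda^i|)=2s$, with equality exactly when all the above inequalities are equalities. In that case only $\mu=\lambda^i$ contributes at the $i$th stage, so the part of degree $2s$ is
$$
 \bigotimes_{i\le d}\bS_{\lambda^i/\lambda^{i-1}}(H^i)=\bigotimes_{i\le d}\bS_{R_i}(H^i)=\bigotimes_{i\le d}(\det H^i)^{\otimes a_i}.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:standard}
Let $X$ be a variety and $m\ge2$. If $m\mid\delta(X^n,e_\lambda,j)$ for all $n$, $\lambda$ and $j$, then $X$ satisfies the K\"unneth and Lefschetz conjectures.
\end{proposition}

\begin{proof}
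Take $n$, $s$ and $\lambda$ from Lemma \ref{lem:line}. By Poincar\'e duality and the hard Lefschetz theorem \cite{DelW}, $(\det H^i)^{\otimes2}\simeq\Lambda(-ib_i)$ as $\Pi$-modules. The $a_i$ are even, so $t(X^n,e_\lambda,s)=1$. Thus $\delta(X^n,e_\lambda,s)$ is 0 or 1, and the hypothesis forces $\rk(X^n,e_\lambda,s)=1$. We omit Tate twists for the rest of the proof.

Let $W\subseteq H^{2s}(X^n)$ and $W^*\subseteq H^{2nd-2s}(X^n)$ be the $V_\lambda$-isotypic components. They are dual under the Poincar\'e pairing. The $S_n$-module $W$ is irreducible and contains an algebraic class $z$ that is not numerically trivial. So all of $W$ is algebraic, and there is an algebraic $z^*\in W^*$ with $\langle z,z^*\rangle=1$.

\underline{Step 1: the K\"unneth conjecture}.
For $1\le\nu\le n$, let $p_\nu,q_\nu:X\times X\times X^{n-1}\to X^n$ be the maps that send $(x,y,w)$ to $w$ with $x$, respectively $y$, inserted in position $\nu$. Let $u_\nu\in H^{2d}(X\times X)$ be the push-forward of $p_\nu^*z\cdot q_\nu^*z^*$. The class $u=\sum_\nu u_\nu$ is algebraic.

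Let $D$ be any degree-preserving linear endomorphism of $H^*(X)$, and write $D_\nu$ for its action on the $\nu$th factor of $H^*(X)^{\otimes n}$. By the projection formula, $\langle(D\otimes1)u_\nu,\Delta\rangle=\langle D_\nu z,z^*\rangle$. By Lemma \ref{lem:line}, $\prod_i\GL(H^i)$ acts on $W$ by the character $\prod_{i\le d}(\det_{H^i})^{a_i}$, and $\sum_\nu D_\nu$ is the derivative of this action. Therefore
$$
 \langle(D\otimes1)u,\Delta\rangle=\sum_{i\le d}a_i\tr(D\mid H^i).
$$
A class in $H^{2d}(X\times X)$ is determined by these pairings as $D$ varies, and the pairing for $\Delta_i$ is $(-1)^i\tr(D\mid H^i)$. Hence
\begin{equation}\label{eq:u}
 u=\sum_{i\le d}(-1)^ia_i\Delta_i.
\end{equation}
The $\Delta_i$ are orthogonal idempotents under composition, and the coefficients in \eqref{eq:u} are distinct and non-zero. So $\Delta_0,\dots,\Delta_d$ are polynomials in $u$, and are algebraic. The remaining $\Delta_i$ are their transposes.

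\underline{Step 2: the Lefschetz conjecture}.
Let $\eta$ be an ample class, and let $L$ be the endomorphism of $H^*(X)$ that is multiplication by $\eta^{d-i}$ on $H^i$ for $i\le d$, and is zero for $i>d$. By Step 1 it is a sum of algebraic correspondences. Every element of $W$ involves exactly $a_ib_i$ factors from $H^i$ for each $i\le d$, and no others. So $L^{\otimes n}$ maps $W$ to $W^*$. It is injective on $W$ by the hard Lefschetz theorem, and $\dim W=\dim W^*$. Thus $z^*=L^{\otimes n}z'$ for some $z'\in W$, which is algebraic.

Let $z'_\nu$ be obtained from $z'$ by applying $L$ to all the factors except the $\nu$th. Let $\theta_\nu$ be the push-forward of $p_\nu^*z\cdot q_\nu^*z'_\nu$ to $X\times X$. Then $\theta=\sum_\nu\theta_\nu$ is algebraic and $(1\otimes L)\theta=u$. For $i\le d$, the component $\theta^i$ of $\theta$ in $H^i\otimes H^i$ is algebraic by Step 1, and \eqref{eq:u} gives
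$$
 (1\otimes\eta^{d-i})\,\theta^i=(-1)^ia_i\Delta_i.
$$
So $\theta^i$ is a tensor of rank $b_i$, and it induces an isomorphism $H^{2d-i}\to H^i$.
\end{proof}

\begin{corollary}\label{cor:varieties}
If there is an $m\ge2$ such that $\dim N^j(Y)\equiv t(Y,1,j)\bmod m$ for all varieties $Y/k$ and all $j$, then the Lefschetz standard conjecture holds for all varieties over $k$. If $k=\C$, then the Hodge conjecture holds for all abelian varieties.
\end{corollary}

\begin{proof}
The first claim follows from Lemma \ref{lem:perm} and Proposition \ref{prop:standard}. It implies the second by a theorem of Andr\'e (\cite{And} Thm.\ 0.6.2).
\end{proof}

Over a finite field $t(M)=\ord_{T=1}P_M(T)$, and the functional equation gives $w(M)=(-1)^{t(M)}$. So the case $m=2$ is Theorem \ref{thm:introweak}(2).

\section{Applications to the parity conjecture}

We now combine the two preceding sections. The field $\Lambda$ is isomorphic to $\C$, so Theorem \ref{thm:ind} applies to reductive groups over $\Lambda$.

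Let $X/k$ be a variety that satisfies the K\"unneth conjecture. Let $\cM$ be the pseudo-abelian category generated by the motives $(X^n,e,j)$, with morphisms given by algebraic cohomology classes. It is a rigid tensor category. We make the usual change of signs in its commutativity constraint, so that total cohomology is a tensor functor $\omega$ from $\cM$ to $\Lambda$-vector spaces. Let $\bar\cM$ be the quotient of $\cM$ by numerical equivalence. It has the same objects as $\cM$.

\begin{theorem}[Jannsen \cite{Jan}, Andr\'e--Kahn \cite{AK1,AK2}]\label{thm:ak}
In this setting, numerically trivial endomorphisms in $\cM$ are nilpotent, and $\bar\cM$ is a semisimple Tannakian category. The projection $\cM\to\bar\cM$ has a section $\sigma$ which is a $\Lambda$-linear tensor functor and is compatible with the commutativity constraints.
\end{theorem}

Let $G$ be the group of tensor automorphisms of $\omega\circ\sigma$. It is reductive, and $\omega\circ\sigma$ identifies $\bar\cM$ with the category of its representations. Every irreducible representation of $G$ is $\omega(M)$ for a motive $M=(X^n,e,j)$, since idempotents lift modulo nilpotent ideals.

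\begin{lemma}\label{lem:GH}
The action of $\Pi$ on $\omega$ is given by a homomorphism $\Pi\to G$. Let $H$ be a Levi subgroup of the Zariski closure of its image. Then every motive $M=(X^n,e,j)$ satisfies
$$
 \rk M=\dim\omega(M)^G,\qquad t(M)=\dim\omega(M)^H.
$$
\end{lemma}

\begin{proof}
The group $\Pi$ respects tensor products and commutes with all morphisms of $\cM$, in particular with those in the image of $\sigma$. This gives the homomorphism. The first formula holds because $eN^j(X^n)=\Hom_{\bar\cM}(\triv,M)$. The unipotent radical of the Zariski closure acts trivially on every composition factor of $\omega(M)$. So $\dim\omega(M)^H$ is the number of trivial composition factors of the $\Pi$-module $\omega(M)=eH^*(X^n)(j)$. By the theory of weights, these all occur in degree $2j$.
\end{proof}

\begin{theorem}\label{thm:modm}
Let $k$ be finitely generated or $\C$, let $X/k$ be any variety, and let $m\ge2$. Suppose that $\rk M\equiv t(M)\bmod m$ for all motives $M=(X^n,e,j)$. Then $\rk M=t(M)$ for all of them. Consequently, on every power of $X$ all Tate (respectively Hodge) classes are algebraic, homological and numerical equivalence coincide, and $\Pi$ acts semisimply on cohomology.
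\end{theorem}

\begin{proof}
By Proposition \ref{prop:standard}, $X$ satisfies the K\"unneth conjecture, so the groups $H\le G$ are defined. Let $V=\omega(M)$ be a non-trivial irreducible representation of $G$. By Lemma \ref{lem:GH} and the hypothesis,
$$
 \dim V^H=t(M)\equiv\rk M=\dim V^G=0\mod m.
$$
By Theorem \ref{thm:ind}, $H=G$. Hence $\rk M=t(M)$ for all $M$.

In $H^{2j}(X^n)(j)$, the dimensions of the spaces of algebraic classes and of $\Pi$-invariant classes both lie between $\dim N^j(X^n)$ and $t(X^n,1,j)$. So all four numbers agree. Finally, the image of $\Pi$ is Zariski dense in the reductive group $G$, which gives semisimplicity.
\end{proof}

This proves Theorem \ref{thm:intromodm}. From now on $k$ is finite. The K\"unneth conjecture then holds for every variety by \cite{KM}, so $G$ is always defined. The parity conjecture only concerns motives with a self-dual $L$-function, and the next lemma supplies enough of these.

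\begin{lemma}\label{lem:central}
There is a central element $\pi\in G$ that has the same eigenvalues as $\Frob$ on $\omega(M)$, for every $M$ in $\cM$. Let $V=\omega(M)$ be a non-trivial irreducible representation of $G$ of odd dimension on which $\pi$ acts trivially. Then $M$ has a self-dual $L$-function, $w(M)=-1$ and $\rk M=0$.
\end{lemma}

\begin{proof}
Frobenius is induced by an algebraic correspondence, and it commutes with all correspondences defined over $k$. So it defines a tensor automorphism $F$ of the identity functor of $\cM$. Its image in $\bar\cM$ is a central element $\pi$ of $G$. If $M$ is simple in $\bar\cM$, then $\pi$ acts on $\omega(M)$ by a scalar $\alpha$. The endomorphism $F_M-\alpha$ is numerically trivial, and hence nilpotent. As idempotents lift, every object of $\cM$ is a direct sum of such motives, and the first claim follows.

For the second claim, all the eigenvalues of $\Frob$ on $V$ are 1. So $V$ is concentrated in weight 0 and $P_M(T)=(1-T)^{\dim V}$. This is self-dual with sign $(-1)^{\dim V}=-1$, while $\rk M=\dim V^G=0$.
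\end{proof}

\begin{theorem}\label{thm:finite}
Let $X$ be a variety over a finite field. The following are equivalent.
\begin{enumerate}[leftmargin=*]
\item Every motive $(X^n,e,j)$ with a self-dual $L$-function and root number $-1$ has positive rank.
\item The parity conjecture holds for every motive $(X^n,e,j)$ with a self-dual $L$-function.
\item The full Tate conjecture holds for all powers of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (3). As $\delta\ge0$ and $\delta(X^n,e,j)+\delta(X^n,1-e,j)=\delta(X^n,1,j)=0$, we have $\rk M=t(M)$ for all $M=(X^n,e,j)$. Since $w(M)=(-1)^{t(M)}$, this gives (2). Clearly (2) implies (1).

Assume (1), and let $Z\le G$ be the Zariski closure of the group generated by $\pi$. It is central, so $G/Z$ is a reductive group. Suppose that it is non-trivial. Theorem \ref{thm:ind}, applied to its trivial subgroup with $m=2$, gives a non-trivial irreducible representation of $G/Z$ of odd dimension. By Lemma \ref{lem:central}, this contradicts (1). So $G=Z$. A central element of a reductive group is semisimple, and therefore
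$$
 \rk M=\dim\omega(M)^G=\dim\omega(M)^{\pi}=\ord_{T=1}P_M(T)
$$
for every $M=(X^n,e,j)$.
\end{proof}

\begin{corollary}\label{cor:bsd}
Suppose that the conditions of Theorem \ref{thm:finite} hold for all surfaces over $k$. Then every abelian variety $A$ over a global function field $K\supseteq k$ has finite Tate--Shafarevich group and satisfies the Birch--Swinnerton-Dyer conjecture, including the formula for the leading term.
\end{corollary}

\begin{proof}
There is an abelian variety $B/K$ such that $A\times B$ is isogenous to the Jacobian $J$ of a smooth projective curve over $K$. A regular projective model of this curve is a surface over $k$. The Tate conjecture for divisors on this surface gives $\rk J/K=\ord_{s=1}L(J,s)$ (see \cite{TateB,Ulm}). The rank is at most the analytic rank for both $A$ and $B$, so equality holds for $A$. By \cite{KT}, this implies that the Tate--Shafarevich group of $A$ is finite and that the leading term formula holds.
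\end{proof}

This completes the proof of Theorem \ref{thm:intromain}. It remains to treat rational coefficients.

\begin{theorem}\label{thm:rational}
Let $X$ be a variety over a finite field $k$. Suppose that every motive $(X^n,e,j)$ with rational coefficients and root number $-1$ has positive rank. Then $G^0$ is a torus and $\Frob$ acts semisimply on $H^*(X)$.

If this holds for all surfaces over $k$, then the $\ell^\infty$-Selmer rank of every abelian variety over a global function field containing $k$ equals its analytic rank.
\end{theorem}

\begin{proof}
Let $\cC$ be the $\Q$-linear category of numerical motives generated by $X$ and the Tate twists. By \cite{Jan} it is semisimple and Tannakian. Numerical equivalence commutes with extension of coefficients, so $\bar\cM$ is the pseudo-abelian envelope of $\cC\otimes\Lambda$. Hence $\omega\circ\sigma$ gives a fibre functor on $\cC$ whose automorphism group is $G$. The Lie algebra of the fundamental group of $\cC$ (\cite{DelC} \S8) is a Lie algebra object $\mathfrak g$ of $\cC$, which this functor takes to the adjoint representation of $G$.

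Suppose that $G^0$ is not a torus. Let $N\ge1$ be the number of its positive roots and $2\rho$ their sum. The derived algebra $\mathfrak s=[\mathfrak g,\mathfrak g]$, its Killing form, and the Casimir operator $\Omega$ on $\bigwedge^N\mathfrak s$ are all defined in $\cC$. In $\bigwedge^N\mathfrak s$ the weight $2\rho$ occurs exactly once, and every other weight is smaller. The operator $\Omega$ acts on a constituent of highest weight $\mu$ by the rational number $(\mu,\mu+2\rho)$. This is strictly less than $(2\rho,4\rho)$ for dominant $\mu<2\rho$. So the object
$$
 M=\ker\Bigl(\Omega-(2\rho,4\rho)\Bigm|\textstyle\bigwedge^N\mathfrak s\Bigr)
$$
of $\cC$ gives a representation of $G$ whose restriction to $G^0$ is irreducible of highest weight $2\rho$. By Weyl's formula its dimension is
$$
 \prod_{\alpha>0}\frac{(3\rho,\alpha)}{(\rho,\alpha)}=3^N.
$$
The central element $\pi$ acts trivially on it. As $M$ is simple, it is cut out of some $(X^n,1,j)$ by a rational numerical idempotent. By nilpotence, this lifts to a rational idempotent on cohomology. Lemma \ref{lem:central} gives $w(M)=-1$ and $\rk M=0$, contrary to the hypothesis.

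So $G^0$ is a torus, and every element of $G$ is semisimple. This applies to $\Frob$, which lies in $G$ by Lemma \ref{lem:GH}.

Finally, let $A$ be an abelian variety over the function field of a smooth projective curve $C/k$. Let $\iota$ be the inclusion of an open subset of $C$ over which $A$ has good reduction, and let $E=H^1(C_{\bar k},\iota_*V_\ell A)$. The $\ell^\infty$-Selmer rank of $A$ is the dimension of the 1-eigenspace of $\Frob$ on $E$, and the analytic rank is that of the generalised 1-eigenspace (see \cite{Sch,TY}). Choose a surface $X$ as in the proof of Corollary \ref{cor:bsd}. By the Leray spectral sequence, $E$ is a subquotient of $H^2(X_{\bar k},\Q_\ell(1))$. So $\Frob$ is semisimple on $E$, and the two ranks agree.
\end{proof}

\begin{remark}
An even defect on $X$ thus produces an odd one on some power of $X$. For example, suppose that the Tate conjecture failed for a surface $X$ by a 4-dimensional piece $V$ of $H^2(X)(1)$, on which $G$ acts through $\SO_4$. The parity conjecture for divisors on $X$ would hold. However, the traceless part of $\Sym^2V$ would be a 9-dimensional piece of $H^4(X\times X)(2)$ with root number $-1$ and rank 0.
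\end{remark}

\begin{remark}
Our argument does not give the full Tate conjecture from the hypothesis of Theorem \ref{thm:rational}. It leaves open the possibility that $G/Z$ comes from the norm one torus of an imaginary quadratic field, all of whose non-trivial irreducible representations over $\Q$ have dimension 2. This is why Theorem \ref{thm:intromain} allows motives with coefficients.
\end{remark}

\end{document}
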